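\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\tE}{\widetilde E}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Zeta functions of $\mu$--constant families via cobordism maps on Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

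\begin{abstract}
The Hodge and topological zeta functions of Denef and Loeser are invariants of a hypersurface singularity which are not determined by its topological type. We prove that they are constant in every family of isolated singularities with constant Milnor number. More precisely, the compactly supported cohomology of each contact locus forms a variation of mixed Hodge structure along such a family. The proof uses a cobordism map on the Floer homology of the monodromy, which we compute by horizontal sections and which is compatible with specialization.
\end{abstract}

\section{Introduction and Main results}
Let $f\in\C\{z_0,\dots,z_n\}$, $n\ge1$, be a germ with $f(0)=0$ and an isolated critical point at the origin. Its Milnor number is $\mu=\dim\C\{z\}/(\partial f)$. A \emph{$\mu$--constant family} is a family $f_\sigma$, $\sigma\in[0,1]$, of such germs with the same Milnor number, whose Taylor coefficients are continuous in $\sigma$. In such a family the topological type is constant, by L\^e and Ramanujam \cite{LR} for $n\ne2$ and by the recent preprint \cite{O1} for $n=2$. Varchenko \cite{Va} proves that the spectrum is constant, and Fern\'andez de Bobadilla and Pe{\l}ka \cite{FP} prove that the multiplicity is constant.

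The spectrum and the multiplicity are both read from one invariant, the Hodge zeta function: the first from its value at infinity and the second from its order at zero \cite{DL3}. We show that the whole function is constant, and hence so is the topological zeta function.

\paragraph{Contact loci and zeta functions}
The $m$--th \emph{contact locus} of $f$ is the affine variety
\[
\cX_m(f)=\{\gamma\in(t\C[t]/t^{m+1})^{n+1}\mid f(\gamma)=t^m\}.
\]
An $m$--th root of unity $\zeta$ acts on it by $t\mapsto\zeta t$. For $\alpha\in\frac1m\Z/\Z$, let $h^{p,q}_{k,\alpha}(\cX_m)$ be the Hodge numbers of the part of $H^k_c(\cX_m,\C)$ on which $\zeta$ acts by $\zeta^{m\alpha}$. For other $\alpha\in\mathbb Q/\Z$ we set them equal to zero. The \emph{Hodge zeta function} is the collection of series
\[
Z^{Hod}_{f,\alpha}(\mathsf T)=\sum_{m\ge1}\sum_{k,p,q}(-1)^kh^{p,q}_{k,\alpha}(\cX_m)\,\mathsf u^p\mathsf v^q(\mathsf{uv})^{-(n+1)m}\,\mathsf T^m .
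\]
Let $h$ be a log resolution of $f$. Write the divisors of $f\circ h$ and of the Jacobian of $h$ as $\sum N_jE_j$ and $\sum(\nu_j-1)E_j$. Let $E_I^\circ$ be the set of points which lie on $E_j$ exactly for $j\in I$. The \emph{topological zeta functions} \cite{DL1} are
\[
Z^{top}_{f,e}(s)=\sum_{I:\ e\mid N_j\ \forall j\in I}\chi\big(E_I^\circ\cap h^{-1}(0)\big)\prod_{j\in I}\frac1{N_js+\nu_j},\qquad e\ge1,
\]
the usual one being $e=1$. By \cite[Section 3]{DL3}, $Z^{Hod}_{f,\alpha}$ is rational, and if $\alpha$ has order $e$ then
\begin{equation}\label{top}
Z^{top}_{f,e}(s)=\lim_{\mathsf u,\mathsf v\to1}(\mathsf{uv}-1)\,Z^{Hod}_{f,\alpha}\big((\mathsf{uv})^{-s}\big),\qquad s=1,2,\dots
\end{equation}

\paragraph{Results}
\begin{thm}\label{main}
\begin{enumerate}[label=\textbf{\Alph*.}]
\item Let $S$ be a smooth complex algebraic curve. Let $f_\sigma$, $\sigma\in S$, be polynomials whose coefficients are regular on $S$, which vanish at the origin and have the same finite Milnor number there. Let $\pi:\cX_m\to S$ be the family of their $m$--th contact loci. Then for all $m$ and $k$ the sheaf $R^k\pi_!\Z$ is a local system. It underlies a variation of mixed Hodge structure with fibers $H^k_c(\cX_m(f_\sigma))$.
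\item In any $\mu$--constant family, all the numbers $h^{p,q}_{k,\alpha}(\cX_m(f_\sigma))$ are independent of $\sigma$. In particular, so are $Z^{Hod}_{f_\sigma,\alpha}$ and $Z^{top}_{f_\sigma,e}$ for all $\alpha$ and $e$.
\end{enumerate}
\end{thm}

The monodromy conjecture for $Z^{top}_{f,1}$ predicts that for each pole $s_0$, the number $e^{2\pi is_0}$ is a monodromy eigenvalue of $f$ at a point of $f^{-1}(0)$ close to the origin \cite{DL1}.

\begin{corollary}\label{cor}
\begin{enumerate}
\item If this conjecture holds for one member of a $\mu$--constant family, then it holds for all members.
\item The projectivized tangent cones of the members of a $\mu$--constant family have isomorphic integral cohomology rings.
\item Part \textbf{B} also holds for a holomorphic family of nonisolated singularities over a disk, provided that its L\^e numbers in some fixed coordinates are defined and constant.
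\end{enumerate}
\end{corollary}

The second item is a cohomological answer, for families, to Zariski's Question B on tangent cones \cite{Za}. Their topological type can change \cite{F}.

\begin{remark}
Topological triviality alone does not explain Theorem \ref{main}. Topologically equivalent germs can have different topological zeta functions \cite{ACLM} and, according to \cite{O2}, even different multiplicities. The constancy of the zeta functions is clear when there is a simultaneous embedded resolution. This covers plane curves and Newton nondegenerate families \cite{LMS}. To our knowledge the general case was open for every $n\ge2$.
\end{remark}

\begin{remark}\label{arc}
Budur, Fern\'andez de Bobadilla, L\^e and Nguyen \cite{BFLN} conjecture that $H_c^*(\cX_m(f))$ is the Floer homology of the $m$--th iterate of the monodromy. The case of plane curves is proved in \cite{BL}. McLean \cite{Mc2} has announced a proof in general, by a jet version of the PSS map \cite{PSS} and a filtration. Proposition \ref{iso} below is a statement of this kind. Its strategy is McLean's, and we do not claim the comparison for a single germ as new. We prove the version we need in full.

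Isomorphisms of groups, one for each $\sigma$, would not give Theorem \ref{main}, because they do not control Hodge numbers. For example, degenerate an elliptic curve to a nodal cubic, and remove a section and the node. All fibers are smooth and homotopy equivalent, but their Hodge numbers differ. The content of part \textbf{A} is that the \emph{specialization maps} are isomorphisms, although $\pi$ is not proper and in general not smooth.
\end{remark}

\paragraph{Motivations}
Zeta functions are computed from resolutions, while the Milnor number is computed from one ideal. Theorem \ref{main} lets one replace a singularity by any convenient member of its $\mu$--constant stratum before resolving it. It also shows that these zeta functions cannot obstruct a simultaneous embedded resolution of a $\mu$--constant family.

\paragraph{Idea of the proof}
We adapt the method by which Chen \cite{Ch} computes the cobordism map of an elementary Lefschetz fibration, building on Seidel \cite{Se2}. There an index formula singles out a few orbits, these orbits bound horizontal sections, and nonnegative curvature leaves no energy for any other curve.

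We apply this to the fibration $\{f(z)=t^m\}$ over the $t$--plane. Taking jets of holomorphic sections at $t=0$ gives a map from Floer homology to the cohomology of a contact locus. The index formula is in Section \ref{index}. The energy constraint makes the map triangular, and the horizontal sections give its diagonal entries $\pm1$.

To obtain smooth moduli spaces we allow $t^m$ to vary among nearby polynomials. This has a second use: the sections for $f_0$ then define cohomology classes on the contact loci of all nearby $f_\sigma$ at once. As in \cite{FP}, we keep one ball for the whole family, so the Floer complex does not change. The cobordism map then trivializes $R\pi_!\Z$.

\section{Preliminaries}
Cohomology is sheaf cohomology with $\Z$--coefficients. On $\C^*$ we use coordinates $e^{2\pi(s+i\theta)}$, and $d^c$ is normalized by $d^c\log|t|^2=d\theta$. The Hamiltonian vector field is defined by $\omega(V_H,\cdot)=-dH$.

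\subsection{Review of fixed point Floer homology}
A \emph{collar} is $\mathcal C=L\times[\rho_0,1]$, where $(L,\alpha_L)$ is a closed contact manifold. It carries the form $\rho\alpha_L$ and a fixed cylindrical almost complex structure $J_{\mathcal C}$.

Let $M\to\R/\Z$ be a bundle of compact manifolds, and $\Lambda$ a 1--form such that $d\Lambda$ is symplectic on the fibers. Near the boundary we require $M=\mathcal C\times\R/\Z$ and $\Lambda=\rho\alpha_L+(\eps\rho+const)\,d\theta$, where $\eps>0$ is less than every period of the Reeb flow. A \emph{periodic orbit} is a section $x$ tangent to $\ker d\Lambda$. Its action is $A(x)=\int_x\Lambda$. We assume that all periodic orbits are nondegenerate.

The \emph{horizontal distribution} is the $d\Lambda$--orthogonal complement of the fibers, and the restriction of $d\Lambda$ to it is the \emph{curvature}. Take a generic compatible almost complex structure on the fibers, equal to $J_{\mathcal C}$ on the collar. It extends uniquely to $\R\times M$ so that the horizontal distribution is invariant and the projection to $\R\times\R/\Z$ is holomorphic.

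The complex $CF$ is generated over $\Z$ by the periodic orbits. Its differential counts rigid holomorphic sections, with input at $s=+\infty$, and it lowers the action. We write $HF$ for its homology and do not use the grading. An $s$--dependent homotopy of the data in which $\eps$ is nondecreasing induces an isomorphism from the homology at $+\infty$ to the homology at $-\infty$. See \cite{Se1}, \cite{Ul}, \cite[Section 6]{FP}.

\subsection{Milnor tubes and caps}
Let $B\subset\C^{n+1}$ be the closed unit ball and $f$ a polynomial with $f(0)=0$.

\begin{definition}
A \emph{tube} is a set $T=\{z\in B\mid|f|\le r_0\}$ in which the origin is the only critical point and whose fibers are transverse to $\partial B$. It is equipped with a 1--form $\lambda_0$ and an almost complex structure $J_0$ such that:
\begin{enumerate}
\item $\lambda_0=d^c|z|^2$ and $J_0=i$ for $|z|\le\frac12$.
\item $f$ is $J_0$--holomorphic. Away from the origin, $J_0$ is compatible with $d\lambda_0$ on the fibers and preserves the horizontal distribution.
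\item A neighborhood of $T\cap\partial B$ in $\{|z|>\frac34\}$ is identified with $\mathcal C\times\{|f|\le r_0\}$, with $\lambda_0=\rho\alpha_L$ and $J_0=J_{\mathcal C}\oplus i$.
\end{enumerate}
\end{definition}

We do not require $B$ to be a Milnor ball. If it is one, a tube exists for small $r_0$. Indeed, trivialize $f$ over $|z|\ge\frac12$, patch $d^c|z|^2$ with the pullback of its restriction to the zero fiber, and then choose $J_0$.

Fix integers $l\ge m\ge1$. Let $\tau:\C\to\C$ be a smooth map such that $\tau(t)/t$ is a positive function of $|t|$, with $\tau=t$ near $0$, $|\tau|$ constant near $\infty$, and $|\tau|^m<r_0$. Let $\kappa(|t|)>0$ equal $1$ near $0$ and a multiple of $|t|^{-l-1/2}$ near $\infty$. On $\C\times T$ put
\[
v=f(z)-\tau(t)^m,\qquad X=\{v=0\},\qquad \cU=\{|v|<\varrho\},\qquad \Pi=(t,v/\kappa).
\]
We take $\varrho$ so small that $|f|<r_0$ on $\cU$, and that $\cU$ meets $\{f=0\}$ only over a disk on which $\tau=t$ and $\kappa=1$.

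\begin{definition}\label{cap}
A \emph{cap} consists of $\tau,\kappa,\varrho$, together with a 1--form $\Lambda$ and an almost complex structure $J$ on $\cU$, such that:
\begin{enumerate}
\item $\Pi:\cU\to\C^2$ is holomorphic, and $J$ is standard near $\{z=0\}$. On $\ker d\Pi$, the form $d\Lambda$ tames both $J$ and $J_0$.
\item For large $|t|$, $(X,\Lambda,J)$ is a half cylinder $[s_0,\infty)\times M$ as above. There $\cU$ is identified with $X\times\{|v|<\varrho\}$, the projection to $X$ is holomorphic, and $\Lambda$ is pulled back from $X$.
\item On the collar, $\Lambda=\rho\alpha_L+(b(s)\rho+b_1(s))d\theta$, where $b$ is nondecreasing and $b=b_1=0$ near $t=0$. There $J$ equals $J_{\mathcal C}$ on the fibers and preserves the horizontal distribution.
\end{enumerate}
\end{definition}

We allow the collar to be shrunk. Let $u:\C\to T$ be a map whose graph is a $J$--holomorphic curve in $\cU$. The function $a_u=(f(u)-\tau^m)/\kappa$ is entire and is $O(|t|^{l+1/2})$. So it is a polynomial of degree at most $l$. Choose $\eta_0>0$ such that, for such polynomials, $\|a\|\le\eta_0$ implies that $|\kappa a|\le\varrho/2$ and that $t^m+a$ is not constant. Let $\cM(x)$ be the space of those $u$ which converge to the periodic orbit $x$ at infinity and have $\|a_u\|<\eta_0$.

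Define
\[
\cL=\{\gamma\in(\C[t]/t^{l+1})^{n+1}\mid|\gamma(0)|<1\},\qquad \cZ(f)=\{\gamma\in\cL\mid f(\gamma)=t^m\},
\]
and let $\ev(u)=\sum_{j\le l}\partial_t^ju(0)\,t^j/j!\in\cL$. Setting $\bar t=0$ in Taylor series is a ring homomorphism, so
\begin{equation}\label{eva}
f(\ev(u))=t^m+a_u .
\end{equation}
In particular $\ev(u)\in\cZ(f)$ exactly when $u$ is a section of $X$.

\begin{lemma}\label{moduli}
\begin{enumerate}
\item Every sequence in $\cM(x)$ has a subsequence converging to a solution $u$ with $\|a_u\|\le\eta_0$, followed by a possibly empty chain of Floer trajectories in $\R\times M$. The jets converge to $\ev(u)\in\cL$.
\item After an arbitrarily small perturbation of the cap over a compact annulus, all $\cM(x)$ are regular.
\end{enumerate}
The same holds for compact families of caps.
\end{lemma}
\begin{proof}
1. Since $b'\ge0$, the function $\log\rho(u)$ is subharmonic. So solutions do not enter the interior of the collar. Over a large disk, on $\{|v|\le\varrho/2\}$, the form $d\Lambda+C\,\Pi^*\omega_{\C^2}$ tames $J$ for large $C$, by condition 1. Outside that disk $u^*d\Lambda\ge0$. Since $\int u^*d\Lambda=A(x)$ and $a_u$ is bounded, the energy is bounded. A sphere bubble would lie in a fiber of $\Pi$, which condition 1 and Stokes' theorem forbid.

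On the end, the equation splits into the Floer equation of $M$ and
\[
(\partial_s+i\partial_\theta)v+2\pi(l+\tfrac12)v=0 .
\]
The latter is nondegenerate, and its only bounded solution on a full cylinder is zero. Hence the usual compactness, gluing and orientation theory applies, and the trajectories which occur are those of $CF$.

2. Over an annulus in the end, away from the collar, add to $\Lambda|_X$ a 1--form which vanishes on the fibers, and change $J$ accordingly. This adds an arbitrary vertical term to the equation. Let $D_u$ be the linearized operator, and let $\phi$ be an element of its cokernel which annihilates all such terms. By the Sard--Smale theorem it suffices to show that $\phi=0$.

We have $df\circ D_u=\kappa\,\bar\partial\,\kappa^{-1}\circ df$. Thus $D_u$ preserves $\ker df$ away from the finite set $\Sigma=u^{-1}(0)$. The restriction of $\phi$ to $\ker df$ solves the adjoint equation and vanishes on an open set, so it vanishes on $\C\setminus\Sigma$. Therefore $\phi=\varphi\,\kappa^{-1}df\otimes dt$ with $\varphi$ holomorphic on $\C\setminus\Sigma$. Decay of $\phi$ on the end gives $\varphi=O(|t|^{-l-2})$.

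Near $\Sigma$ the structure $J$ is standard, so $\phi$ is holomorphic there. Evaluating it on $u'$ shows that $\varphi\cdot(t^m+a_u)'$ is entire. This function tends to zero at infinity and $(t^m+a_u)'\not\equiv0$. Hence $\varphi=0$.
\end{proof}

\subsection{Periodic orbits}\label{orbits}
Given a tube, we construct a cap whose periodic orbits are known. Other models of the monodromy adapted to a resolution are built in \cite{Mc1}, \cite{FP}. Ours is K\"ahler near the singular point, which makes the curvature nonnegative there.

\paragraph{Resolution}
Let $h:Y\to\C^{n+1}$ be a sequence of blow--ups with smooth centers over the origin, such that over $B$ the divisor $D=\sum N_jE_j$ of $f\circ h$ has simple normal crossings. Let $E_0$ be the part of the strict transform over $B$, so $N_0=\nu_0=1$. By \cite[Lemma 2.9]{BFLN} we may assume
\begin{equation}\label{sep}
N_i+N_j>m\quad\text{whenever }i\ne j\text{ and }E_i\cap E_j\ne\emptyset .
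\end{equation}
Put $\mathcal I=\{i: N_i\mid m\}$ and $k_i=m/N_i$. The set $D'=D\setminus\bigcup_{i\in\mathcal I}E_i^\circ$ is compact and lies over the origin.

Choose integers $w_0=0$ and $w_j>0$ for $j\neq0$, such that $-\sum w_jE_j$ is relatively very ample. Choose a tuple $g$ of polynomials whose pullbacks generate the corresponding ideal and embed $Y$ in the product of $\C^{n+1}$ with a projective space.

For $i\in\mathcal I$, each point of $E_i^\circ$ has coordinates $(z_i,y)$ in which $f\circ h=z_i^{N_i}$. The hypersurface $f\circ h=\tau^m$ is there the union of the branches $z_i=\zeta\tau^{k_i}$ with $\zeta^{N_i}=1$. Let $\cN_i$ be its normalization near $E_i^\circ$. It is smooth, $\tau$ is a submersion on it, and the zero fiber $\tE_i$ is an $N_i$--sheeted cover of $E_i^\circ$.

\paragraph{The 1--form}
Let $s_j$ be the canonical section of $\mathcal O(E_j)$, and fix Hermitian metrics. Let $\chi(z)$ be a cutoff function, equal to $1$ near the origin and supported in $|z|<\frac12$. Put
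\[
\psi=|z|^2+\delta\chi\log|g|^2+\delta'\chi^2\sum_j\|s_j\| .
\]
For small $\delta$, the Levi form of the first two terms extends to a K\"ahler form $\omega_Y$ on $h^{-1}(B)$. Locally $\chi^2\|s_j\|=\varphi^2|z_j^{1/2}|^2$ with $\varphi$ smooth. Completing a square shows that its Levi form is at least $-C\omega_Y$. So for small $\delta'$ we have $dd^c\psi\ge\frac12\omega_Y$ away from $D$.

On $T\setminus f^{-1}(0)$, let $\lambda=d^c\psi$ for $|z|\le\frac12$ and $\lambda=\lambda_0$ elsewhere. Then $J_0$ is compatible with $d\lambda$ on the fibers and preserves its horizontal distribution. The curvature is nonnegative for $|z|\le\frac12$ and bounded elsewhere.

\begin{lemma}\label{corner}
Near a point of $D'\cap E_I^\circ$, take coordinates $((z_j)_{j\in I},y)$ with $f\circ h=\prod z_j^{N_j}$, and put $\zeta_j=\log z_j$. There are smooth positive functions $A_j$ with the following property. If $F=\sum q_j\log|z_j|^2+\text{smooth}$, then on a small polydisk its Hamiltonian vector field for $dd^c\psi$ satisfies
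\[
d\zeta_j(V_F)=\sqrt{-1}\,q_jA_j/|z_j|+O(1),\qquad dy(V_F)=O(1).
\]
\end{lemma}
\begin{proof}
Up to a pluriharmonic function, $\psi$ is a smooth function plus $\sum_{j\in I}|z_j|e_j$, where $e_j>0$ is smooth. In the coordinates $(\zeta,y)$ its Levi matrix has entries
\[
\psi_{j\bar j}=\tfrac14|z_j|e_j+O(|z_j|^2),\qquad \psi_{j\bar k}=O(|z_jz_k|)\ \ (j\neq k),\qquad \psi_{j\bar y}=O(|z_j|).
\]
The block $\psi_{y\bar y}$ is bounded and uniformly positive. Let $(\hat v_j/|z_j|,v_y)$ be the gradient of $F$. Up to a positive constant factor, it solves
\begin{align*}
\tfrac14e_j\hat v_j+O(|z_j|)(|\hat v|+|v_y|)&=q_j+O(|z_j|),\\
O(|\hat v|)+\psi_{y\bar y}v_y&=O(1).
\end{align*}
This is a small perturbation of an invertible triangular system, so $\hat v$ and $v_y$ are bounded. The first line then gives $\hat v_j=4q_j/e_j+O(|z_j|)$. Finally $V_F=J_0\nabla F$.
\end{proof}

\paragraph{The Morse function}
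For $i\in\mathcal I$ choose a function
\[
F_i=\sum_{j\ne i}\log\|s_j\|^2+\text{smooth}
\]
on $h^{-1}(T)$ which is Morse on $E_i^\circ$. We require $F_0=-\rho$ on the collar. Choose finitely many polydisks as in Lemma \ref{corner}, each meeting only the $E_j$ through its center, such that the polydisks of half the size cover $D'$. Make them so small that for $F=\log|f|^2$ and $F=F_i$, the argument of $d\zeta_j(V_F)$ is within $\pi/4$ of $\pi/2$ whenever $q_j>0$.

Let $\vartheta$ be smooth, with $\vartheta=0$ on $(-\infty,0]$, $\vartheta'>0$ on $(0,\infty)$ and $\vartheta(x)=x$ for $x\ge1$. Put
\[
G=\sum_{i\in\mathcal I}\vartheta(F_i+C_0).
\]
The support of the $i$--th term meets $D$ only in $E_i^\circ$. So the supports are disjoint where $|f|$ is small. Take $C_0$ so large that the half polydisks cover $D\cap\{G\le3\}$, and that $G\ge4$ on the collar and at the critical points of all $F_i|_{E_i^\circ}$.

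We also write $G$ for its pullback to $\tE_i$. For $a>0$ the set $\tE_i^{a}=\{G\ge a\}\subset\tE_i$ is compact. A \emph{critical point} will mean a critical point $p$ of $G$ on some $\tE_i$ with $G(p)>0$. Its Morse index is $\ind p$.

\paragraph{The model cap}
We use two small parameters, first $\eps$ and then $r$. Constants $C$ and $O(\cdot)$ are independent of both, and $o(1)$ refers to $r\to0$ with $\eps$ fixed.

Write $t'=t/r=e^{2\pi(s+i\theta)}$. We measure derivatives in a fixed rotation invariant metric on the $t'$--plane which is cylindrical at infinity. Take $\tau=r\varsigma(t')$, where $\varsigma(t')=t'$ for $|t'|\le1$, $|\varsigma|$ is nondecreasing, and $|\varsigma|=2$ for $|t'|\ge3$. Take $\kappa=1$ for $|t'|\le1$. Let $\beta(s)$ be nondecreasing, equal to $0$ for $|t'|\le3$ and to $1$ for $|t'|\ge4$. On $X\setminus\{t=0\}$ put
\[
\Lambda_r=\lambda-\eps\beta G\,d\theta .
\]
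Let $J$ equal $J_0$ on the fibers, preserve the horizontal distribution of $d\Lambda_r$, and make $t$ holomorphic. For $|t'|\le1$ it is the restriction of $i\oplus J_0$.

Extend $J$ to a thin $\cU$ by $i\oplus J_0$ for $|t'|\le\frac12$, and as a product as in Definition \ref{cap} for $|t'|\ge1$. Both extensions make $\Pi$ holomorphic and they agree on $TX$, so they can be patched in between. The 1--form of the cap is the corresponding extension of $\Lambda_r$, with $\lambda$ deformed linearly to $\lambda_0$ as $|t'|$ decreases from $\frac12$ to $\frac14$. Finally, perturb $J$ on the end and $\Lambda_r$ over $4\le|t'|\le5$ to achieve regularity. We take these perturbations of size $o(1)$ in $C^\infty$, and absorb them in the error terms.

Trivialize $\cN_i$ smoothly over $\tE_i^1$ for small $\tau$. This gives a map $\C\times\tE_i^1\to X$, which is an embedding for $t\ne0$. On $\cN_i$ we have
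\begin{equation}\label{psi}
\psi=\delta k_iw_i\log|\tau|^2+\text{smooth}+|\tau|^{k_i}\cdot\text{smooth}.
\end{equation}
Hence $\tE_i$ has a symplectic form $d\lambda^i$, compatible with $J_0$, such that the following hold on $\C\times\tE^1_i$ as $r\to0$.
\begin{enumerate}[label=(\alph*)]
\item $J$ converges, uniformly with all derivatives, to the structure whose holomorphic sections are the maps $u:\C\to\tE^1_i$ with
\begin{equation}\label{limit}
\partial_su+J_0\partial_\theta u+\eps\beta(s)\nabla G(u)=0 .
\end{equation}
\item For $t\ne0$, the symplectic forms of the fibers converge uniformly to $d\lambda^i$. The horizontal distribution is within $O(\eps)+o(1)$ of the product one.
\item For $|t'|\ge3$ we have $\lambda=\lambda^i+\delta k_iw_i\,d\theta+o(1)$ in $C^\infty$.
\end{enumerate}
The constant maps to critical points solve (\ref{limit}). They are the \emph{horizontal sections} of the limiting fibration.

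\begin{lemma}\label{per}
For small $\eps$ and $r$, the model cap has one periodic orbit $x_p$ for each critical point $p\in\tE_i$, $i\in\mathcal I$, and no others. It is nondegenerate, and
\[
A(x_p)=\delta k_iw_i-\eps G(p)+o(1).
\]
\end{lemma}
\begin{proof}
By (c), on $\tE_i^2$ the return map converges to the time one map of $\eps G$. For small $\eps$ its fixed points are the critical points, and they are nondegenerate. This gives the orbits $x_p$ and their actions. It remains to exclude an orbit through one of the half polydisks.

Let $F=\log|f|^2$. The symplectic complement of $\ker df$ is the complex line spanned by $V_F$. So $\ker d\Lambda_r$ is spanned by $\partial_\theta+V$ with $V=\eps V_G+cV_F$, where $c\in\C$ is determined by
\[
\sum_j N_j\,d\zeta_j(V)=2\pi\sqrt{-1}\,m .
\]
On the support of the $i$--th term of $G$, the $|z_j|$ with $j\ne i$ are bounded below. By Lemma \ref{corner}, $d\zeta_j(V_G)$ and $dy(V_G)$ are therefore bounded. Also $\min_j|z_j|=o(1)$. It follows that
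\[
c=\frac{2\pi m+O(\eps)+o(1)}{\sum_jN_j^2A_j/|z_j|}.
\]
Consequently $dy(V)$ and $d\log|z_j|(V)$ are $O(\eps)+o(1)$, and the orbit stays in the polydisk.

We claim that every $\arg z_j$ strictly increases along it. The term $cV_F$ contributes positively. On the support of the $i$--th term of $G$, the term $\eps V_G$ contributes nonnegatively for $j\ne i$. For $j=i$ it contributes $O(\eps)$, while $cV_F$ contributes $2\pi k_i+O(\eps)+o(1)$. This proves the claim.

A closed orbit would thus have winding numbers $n_j\ge1$, $j\in I$, with $\sum N_jn_j=m$. This contradicts (\ref{sep}) if $|I|\ge2$, and the definition of $D'$ if $|I|=1$.
\end{proof}

\section{A formula for the index}\label{index}
From now on we assume that $l\ge2m\nu_j$ for all $j$. Write $\cZ=\cZ(f)$. An arc whose jet is in $\cZ$ lifts to $Y$. By (\ref{sep}) the lift is centered on some $E_i^\circ$ with $i\in\mathcal I$, and has contact order $k_i$ with it. Let $\cZ_i$ be the set of jets of such arcs. The next lemma is a variant of results in \cite[Section 2]{BFLN}.

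\begin{lemma}\label{strata}
\begin{enumerate}
\item The $\cZ_i$ are disjoint. The function $w:\cZ\to\Z$ equal to $k_iw_i$ on $\cZ_i$ is upper semicontinuous, and each $\cZ_i$ is open and closed in its level set.
\item $\cZ_i$ is a complex submanifold of $\cL$ of codimension $l+1-m+k_i\nu_i$. There is a submersion $\varpi$ from $\cZ_i$ onto the interior of $\tE_i$, which sends the jet of a section of $\cN_i$ to its value at $0$. The complex $R\varpi_!\Z$ is a shift of $\Z$.
\item Let $u$ be a holomorphic germ with $f(u)=t^m$ and jet in $\cZ_i$. Let $\xi$ be a holomorphic vector field along $u$, with $df(\xi)=0$, whose jet is tangent to $\cZ_i$. Then $\xi$ is the image of a holomorphic vertical vector field $\xi'$ along the corresponding section of $\cN_i$, and $\xi'(0)=d\varpi(\xi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\widetilde\cZ_i$ be the set of $l$--jets in $Y$, centered in the interior of $E_i^\circ$, on which $f\circ h=t^m$. In the coordinates $(z_i,y)$ this equation says $z_i\equiv\zeta t^{k_i}$ modulo $t^{l+1-m+k_i}$. So $\widetilde\cZ_i$ is a bundle over the interior of $\tE_i$, with fiber $\C^{nl+m-k_i}$.

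Along these jets the Jacobian of $h$ has order $e=k_i(\nu_i-1)\le l/2$. Let $h_l$ be the induced map on $l$--jets. By \cite[Lemma 3.4]{DL2}, in the form given in \cite[Section 1]{ELM}, the fiber of $h_l$ through such a jet is isomorphic to $\C^e$, and its members agree modulo $t^{l+1-e}$. Hence $\widetilde\cZ_i=h_l^{-1}(\cZ_i)$, the $\cZ_i$ are disjoint, and the bundle projection descends to a map $\varpi$.

Regard $\gamma\in\cZ$ as a polynomial arc. Then $w(\gamma)$ is the order of $g(\gamma)$, which is upper semicontinuous. The lift of $\gamma$ is $(\gamma,[t^{-w}g(\gamma)])$. On a level set of $w$ its $l$--jet is continuous in $\gamma$, which proves 1.

By discarding the terms of $g(\gamma)$ of order less than $w$, this jet extends holomorphically to a neighborhood of $\cZ_i$ in $\cL$, as a jet in the ambient space of $Y$. Its composition with $h_l$ is a holomorphic retraction of $\widetilde\cZ_i$. The image of a retraction is a submanifold, and $h_l$ embeds it onto $\cZ_i$ because it has a holomorphic left inverse. The kernel of $dh_l$ has dimension $e$ and is tangent to $\widetilde\cZ_i$. So $\widetilde\cZ_i\to\cZ_i$ is a submersion with fibers $\C^e$, which gives the codimension. For a holomorphic submersion whose fibers are affine spaces, the direct image of $\Z$ with compact supports is a shift of $\Z$. Applying this to the two maps from $\widetilde\cZ_i$ proves 2.

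In 3, we have $\xi\equiv dh(\xi'')$ modulo $t^{l+1}$ for some $\xi''$ tangent to $\widetilde\cZ_i$. The matrix $dh^{-1}$ has a pole of order at most $e$. So $\xi'=dh^{-1}\xi$ is holomorphic and $\xi'(0)=\xi''(0)$. Its $z_i$--component vanishes because $df(\xi)=0$.
\end{proof}

For a critical point $p$, let $\Delta_p$ be the set of interior points of $\tE_i$ whose upward gradient line converges to $p$. It has dimension $\ind p$.

\begin{theorem}\label{indthm}
Let $u\in\cM(x_p)$ come from a section of $\cN_i$ which stays in a small ball around $p$. Then
\[
\ind D_u=2n-\ind p+2(l+1-m+k_i\nu_i).
\]
This is the real codimension of $\varpi^{-1}(\Delta_p)$ in $\cL$.
\end{theorem}
\begin{proof}
Let $\mathcal V$ be the vertical bundle of $\cN_i$ along $u$. Its linearized operator has the same index as the linearization of (\ref{limit}) at $p$. If slow exponential growth is allowed, that index is $2n$, as for $\bar\partial$. Requiring decay lowers it by the number of negative eigenvalues of the Hessian. So it is $2n-\ind p$. The operator $\kappa\bar\partial\kappa^{-1}$ is surjective and its kernel has real dimension $2(l+1)$.

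Over $\C^*$ a splitting of $df$ identifies $\mathcal V\oplus\C$ with the pullback of the tangent bundle of $T$. In this splitting $D_u$ is triangular, with the two operators above on the diagonal. So $\ind D_u$ is the sum of their indices plus twice the order at $t=0$ of the determinant of the identification. In the frame $\partial_y$, $(N_iz_i^{N_i-1})^{-1}\partial_{z_i}$, this determinant is a unit times $z_i^{\nu_i-N_i}$. Its order is $k_i\nu_i-m$. The last assertion follows from Lemma \ref{strata}.
\end{proof}

\section{Proof of the main results}

\subsection{Energy constraint}
We continue with the model cap. Let $p\in\tE_i$ be a critical point, and let $u\in\cM(x_p)$ satisfy $\ev(u)\in\cZ$. By (\ref{eva}), $u$ is a section of $X$. Write $w(u)=w(\ev(u))$.

On $\C^*$, the form $u^*d\Lambda_r$ is the sum of the vertical energy density and the curvature. By (\ref{psi}) and Stokes' theorem its integral is $A(x_p)-\delta w(u)$. For $|t'|\le3$ the curvature is pulled back from $T$ by $\tau^m$. This map has nonnegative Jacobian and area $o(1)$, so the integral of the curvature there is at least $-o(1)$. For $|t'|\ge3$ the curvature is $-\eps\beta'G\,ds\wedge d\theta$. Thus the vertical energy $\mathcal E(u)$ satisfies
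\begin{equation}\label{energy}
0\le\mathcal E(u)\le\delta\big(k_iw_i-w(u)\big)+\eps\int\beta'\big(G(u)-G(p)\big)\,ds\,d\theta+o(1).
\end{equation}

\begin{lemma}\label{confine}
Fix $0<\eta<1$. For small $\eps$ and $r$, every such $u$ has $w(u)\le k_iw_i$. If equality holds, then $u$ is given by a map $\C\to\tE_i^2$, and everywhere
\[
G(u)>G(p)-\eta,\qquad |du|\le\eta .
\]
\end{lemma}
\begin{proof}
The first assertion follows from (\ref{energy}), since $w$ is an integer and $\eps\ll\delta$. Assume equality. Then $\mathcal E(u)\le C\eps$.

\emph{Step 1: at points $t_0$ with $u(t_0)\in\tE_i^2$, the derivative $|du|$ tends to zero uniformly as $\eps\to0$.} If the graph of $u$ accumulates in $\{0\}\times\tE_i^1$, then $u$ is a smooth section of $\cN_i$ near $0$. So the part of the graph in $\C\times\tE_i^1$ is a proper holomorphic curve. By (b), its area over the disk of radius $a\le1$ around $t_0$ is at most $C(a^2+\eps)$.

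Suppose that $u$ leaves $\tE_i^1$ within distance $a/2$ of $t_0$. It does not enter the collar, so the graph contains a path from $\{G=2\}$ to $\{G=1\}$. There are at least $(Ca)^{-1}$ disjoint balls of radius $a/4$ centered on this path. By (a) and the monotonicity lemma, the graph has area at least $a^2/C$ in each. Hence $a\le C(a^2+\eps)$, which is false for a fixed small $a$ and small $\eps$.

So on the disk of radius $a/2$, $u$ is a map to $\tE_i^1$ of energy $O(\eps)$. It solves a Cauchy--Riemann equation with inhomogeneous term $O(\eps)$. The mean value inequality \cite[Section 4.3]{MS} gives the claim.

\emph{Step 2: the bound on $G$.} Near infinity $u$ is close to $p$. If the bound fails, take $t_0$ of largest modulus with $G(u(t_0))=G(p)-\eta$. For $|t|\ge|t_0|$ the map $u$ stays in $\tE_i^3$.

Fix a large number $\ell$. In the part of this region where $\beta=1$, there is a circle $s=const$, at distance at most $\ell+C$ from $t_0$, on which $\int|\partial_su|^2d\theta\le C\eps/\ell$. By the equation, the square of the length of its image is at most $C(\eps/\ell+\eps^2)$. The integral of $\lambda^i$ over this loop has the same bound. By Step 1, for small $\eps$ we have $G(u)\le G(p)-\eta/2$ on the circle. By (c), the action of the loop is therefore at least
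\[
A(x_p)+\eps\big(\eta/2-C/\ell-C\eps\big)-o(1).
\]
But the action of $u(s,\cdot)$ increases to $A(x_p)$ in this region, up to an error $o(1)$. For $C/\ell<\eta/4$ and small $\eps,r$ this is a contradiction.
\end{proof}

\begin{lemma}\label{horizontal}
Let $p\in\tE_i$ and $p'\in\tE_j$ be critical points with $k_iw_i=k_jw_j$ and $G(p)=G(p')$. For small $\eps$ and $r$, the map $\ev:\cM(x_p)\to\cL$ misses $\varpi^{-1}(\Delta_{p'})$ if $p'\ne p$. It meets $\varpi^{-1}(\Delta_p)$ at exactly one solution, and transversely.
\end{lemma}
\begin{proof}
\emph{The limiting equation.} We show, as in \cite{SZ}, that a solution $u:\C\to\tE_i^2$ of (\ref{limit}) with small $\sup|du|$ is independent of $\theta$. Trivialize $u^*T\tE_i$ by parallel transport along a ray and then around the circles, correcting by their small holonomy. The linearized operator becomes $\bar\partial$ plus a uniformly small term of order zero.

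Consider Sobolev spaces which allow growth slower than $|t'|^{1/2}$. By Liouville's theorem, $\bar\partial$ is an isomorphism on the subspace of functions vanishing at $0$. So the linearized operator is injective on this subspace. By rotation invariance $\partial_\theta u$ is in its kernel, hence $\partial_\theta u=0$.

Thus $u$ is a reparametrized downward gradient line. If it converges to $p''$, then $G(u(0))\ge G(p'')$, with equality only for the horizontal section $u\equiv p''$.

At $u\equiv p$ the same injectivity shows that the elements of the kernel are independent of $\theta$. So evaluation at $0$ identifies the kernel with the positive eigenspace of the Hessian, which is a complement of $T_p\Delta_p$. Its dimension equals the index $2n-\ind p$, so the operator is surjective.

\emph{Small $r$.} Fix $\eps$. Take solutions $u_r\in\cM(x_p)$ with $\ev(u_r)\in\varpi^{-1}(\Delta_{p'})$ and $r\to0$. By Lemma \ref{confine}, $j=i$, and a subsequence converges to a solution $u$ of (\ref{limit}) with small derivative, followed by Floer trajectories of $\eps G$. Let $p''$ be the limit of $u$ at infinity. The action gives $G(p'')\ge G(p)$, strictly if a trajectory breaks off. On the other hand, $u(0)$ is in the closure of $\Delta_{p'}$. So
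\[
G(p)=G(p')\ge G(u(0))\ge G(p'')\ge G(p).
\]
Hence nothing breaks off, $p'=p$ and $u\equiv p$.

By the implicit function theorem in $\C\times\tE_i^1$, for small $r$ there is exactly one solution $u_p$ near this horizontal section with $u_p(0)\in\Delta_p$. Moreover, no nonzero element $\xi'$ of the kernel of its vertical operator has $\xi'(0)$ tangent to $\Delta_p$.

\emph{Transversality.} Let $\xi\in\ker D_{u_p}$, with $d\ev(\xi)$ tangent to $\varpi^{-1}(\Delta_p)$. Then $df(\xi)/\kappa$ is a polynomial of degree at most $l$ whose $l$--jet vanishes. So $df(\xi)=0$. It follows that $\xi$ comes from an element $\xi'$ of the vertical kernel with $\xi'(0)$ tangent to $\Delta_p$. This is clear for $i=0$, and is Lemma \ref{strata}(3) for $i\ne0$. Hence $\xi=0$.

So $\ker D_{u_p}$ injects into the normal space of $\varpi^{-1}(\Delta_p)$. By Theorem \ref{indthm} this injection is an isomorphism.
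\end{proof}

\subsection{Cobordism maps}
Consider any regular cap. Put
\[
\Omega=\{\gamma\in\cL\mid\|f(\gamma)-t^m\|<\eta_0\},\qquad K=\bigcup_x\ev(\cM(x)).
\]
By (\ref{eva}) and Lemma \ref{moduli}, $K$ is closed in $\Omega$, and its closure $\overline K$ in $\cL$ is compact.

The smooth simplices in $\Omega$ which, together with their faces, are transverse to the evaluation maps compute the cohomology of open subsets of $\Omega$. To an orbit $x$ associate the cochain whose value on such a simplex is the signed number of isolated points in its fiber product with $\cM(x)$. The ends of a one dimensional fiber product come from the faces of the simplex and from breaking off one rigid trajectory. So, with the usual signs, this is a chain map. It induces $HF\to H^*(\Omega,\Omega\setminus K)$.

Let $Z$ be a locally compact Hausdorff space with a proper map to $\cL$. Call $Z$ \emph{adapted} to the cap if each of its points over $\overline K$ lies over $\Omega$. Then the preimage of $K$ is a compact subset of the open preimage of $\Omega$. Pullback and extension by zero give the \emph{cobordism map}
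\[
\Phi_Z:HF\to H^*_c(Z).
\]
It commutes with restriction to closed subsets of $Z$. The space $\cZ(f)$ is always adapted, and its map does not change if we decrease $\varrho$ and $\eta_0$. For a path of caps with a common $\eta_0$, we define adaptedness using the union of the sets $K$ and the intersection of the sets $\Omega$.

\begin{lemma}\label{inv}
\begin{enumerate}
\item Consider a path of caps with a fixed end, along which $f$ and the tube may vary. If $Z$ is adapted to the path, then its endpoints define the same map $\Phi_Z$.
\item The maps $\Phi_{\cZ(f)}$ of two caps for the same tube differ by an isomorphism of Floer homologies.
\end{enumerate}
\end{lemma}
\begin{proof}
In 1, the parametrized moduli spaces give a chain homotopy, by Lemma \ref{moduli}.

In 2, note that the conditions on $\tau$, $\kappa$, $b$ and $\Lambda$ are convex, since $d\Lambda$ must tame the fixed $J_0$. Given these, $J$ is a section of a bundle with contractible fibers: one chooses a tame structure on $\ker d\Pi$ and an off--diagonal term. We may decrease $\varrho$ as needed.

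So we can join the two ends by a homotopy, putting the end with the larger $\eps$ at $s=+\infty$. Thicken this homotopy by $v$ as in Definition \ref{cap}; its bounded solutions again have $v=0$. Glue it to the cap with the smaller $\eps$ along a long neck. The map of the glued cap is the continuation isomorphism followed by the map of that cap. The glued cap is joined to the other cap by a path with fixed end, and 1 applies.
\end{proof}

Action filtrations defined by a resolution are used in \cite{Mc1}, and to study PSS maps in \cite{GP}. In the next proof we refine such a filtration until only horizontal sections contribute.

\begin{prop}\label{iso}
Suppose that $l\ge2m\nu_j$ for all $j$, for some resolution as in Section \ref{orbits}. Then for every tube and every regular cap, $\Phi_{\cZ(f)}:HF\to H_c^*(\cZ(f))$ is an isomorphism.
\end{prop}
\begin{proof}
By Lemma \ref{inv} we may use the model cap. Choose $3=\mathfrak g_0<\dots<\mathfrak g_N$, with $\mathfrak g_N>\max G$, such that each interval between them contains at most one critical value. Choose them and $\eta$ so that each $\mathfrak g_j$ is at distance more than $2\eta$ from all critical values. Then take $\eps<\delta/(4\mathfrak g_N)$ and $r$ small enough for the lemmas above.

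The function $\mathfrak a=\delta w-\eps\,G\circ\varpi$ on $\cZ$ is upper semicontinuous, by Lemma \ref{strata}. Let $c$ range over the numbers $\delta k-\eps\mathfrak g_j$, $k\in\Z$. Let $CF^{<c}$ be the subcomplex of action less than $c$, and let $K_c$ be the union of $\ev(\cM(x))$ over $A(x)<c$. It is closed in $\Omega$. Lemmas \ref{per} and \ref{confine} give
\[
K_c\cap\cZ\subset\{\mathfrak a<c\}.
\]
So for $c<c'$ the construction of $\Phi$ gives maps
\begin{equation}\label{graded}
H(CF^{<c'}/CF^{<c})\to H^*(\Omega\setminus K_c,\Omega\setminus K_{c'})\to H_c^*(\{c\le\mathfrak a<c'\}),
\end{equation}
compatible with the long exact sequences of triples. By the five lemma, it suffices to show that (\ref{graded}) is an isomorphism for consecutive $c,c'$.

In that case $\{c\le\mathfrak a<c'\}$ is a disjoint union of sets $\varpi^{-1}(P)$, over those $i$ with a given value of $k_iw_i$. Here $P$ is the subset $\{\mathfrak g_{j-1}<G\le\mathfrak g_j\}$ or $\{G\le\mathfrak g_0\}$ of the interior of $\tE_i$. The quotient complex is generated by the $x_p$ with $p$ in these sets $P$.

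The upward gradient flow of $F_i$ exists for all positive time, because superlevel sets are compact and the gradient points inward on the collar. The sets $\Delta_p\cap P$, $p\in P$, are disjoint contractible manifolds, closed in $P$. The flow maps their complement to the top level of $P$, and the fibers are half--open intervals. So the complement has no compactly supported cohomology. Put $W_p=\varpi^{-1}(\Delta_p\cap P)$. By Lemma \ref{strata}, restriction gives
\[
H_c^*(\{c\le\mathfrak a<c'\})\cong\bigoplus_pH_c^*(W_p),
\]
and each summand is $\Z$, generated by the class dual to a point.

By Lemma \ref{horizontal}, the cochain of $x_p$ restricts to zero on $W_{p'}$ for $p'\ne p$. On $W_p$ it restricts, up to sign, to the cocycle dual to a point. These classes form a basis. Since we have a chain map, the differential of the quotient complex vanishes, and (\ref{graded}) is an isomorphism.
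\end{proof}

\paragraph{Proof of part A of Theorem \ref{main}}
\begin{proof}
We may assume $\mu>0$, since otherwise the fibers of $\pi$ are affine spaces and $\pi$ is a submersion. Fix $m$. A resolution satisfying (\ref{sep}) over the generic point of a component of $S$ specializes to all but finitely many $\sigma$, with the same numbers $N_j,\nu_j$. So one integer $l$ satisfies the hypothesis of Proposition \ref{iso} for all $\sigma$.

Fix a point of $S$, which we call $0$. Rescale $z$ so that $B$ is a Milnor ball for $f_0$ containing no other critical point. Choose a tube $T_0$ and a regular cap for $f_0$.

\emph{Step 1: caps for nearby parameters.} For $\sigma$ near $0$, the Milnor numbers of the critical points of $f_\sigma$ in $B$ add up to $\mu(f_0)$. By hypothesis, the origin is therefore the only one. Put $T_\sigma=B\cap\{|f_\sigma|\le r_0\}$.

Let $B'$ be a ball around the origin, so small that $\cU\cap(\C\times2B')$ misses the end and lies in the region where $J$ is standard. By Ehresmann's theorem there are diffeomorphisms $\Theta_\sigma:T_0\to T_\sigma$, depending smoothly on $\sigma$, with $\Theta_0=id$ and $f_\sigma\circ\Theta_\sigma=f_0$ outside $B'$. Transport $\lambda_0$ and $J_0$ by $\Theta_\sigma$ on $|z|\ge\frac34$, and patch them with the standard structures on $|z|\le\frac12$. This makes $T_\sigma$ a tube with the same collar.

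In the same way, transport $\Lambda$ and $J$ by $id\times\Theta_\sigma$, after halving $\varrho$. Over $2B'\setminus B'$, patch $J$ with the standard structure. The two are close and both make the map $\Pi$ of $f_\sigma$ holomorphic. Taming is an open condition. So we obtain caps for all $f_\sigma$ with $\sigma$ near $0$, with the same $\eta_0$ and the same Floer complex. By Lemma \ref{moduli}, all their evaluation maps take values in one compact set $\overline K\subset\cL$.

\emph{Step 2: specialization.} Let $I\subset S$ be a short semialgebraic arc from $0$ to a point $\sigma$. Put
\[
\cZ_I=\{(\sigma',\gamma)\mid\sigma'\in I,\ \gamma\in\cZ(f_{\sigma'})\}.
\]
Its projection to $\cL$ is proper. For $\gamma\in\overline K\cap\cZ(f_{\sigma'})$ and $\sigma''\in I$, the norm of $f_{\sigma''}(\gamma)-t^m$ tends to zero uniformly as $I$ shrinks. So for short $I$, the space $\cZ_I$ is adapted to the path of caps over $I$, which we may take to be regular. The cap of $f_0$ thus gives a map
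\[
\Phi_I:HF\to H_c^*(\cZ_I).
\]
Let $\mathrm{res}_0$ and $\mathrm{res}_\sigma$ be the restrictions to the two end fibers. Then $\mathrm{res}_0\circ\Phi_I$ is the cobordism map of $f_0$. By Lemma \ref{inv}(1), $\mathrm{res}_\sigma\circ\Phi_I$ is the cobordism map of $f_\sigma$. Both are isomorphisms, by Proposition \ref{iso}. Here we use that $B$ need not be a Milnor ball for $f_\sigma$.

By Hardt's triviality theorem \cite{Ha}, for short $I$ we have $\cZ_I\setminus\cZ(f_0)\cong\cZ(f_\sigma)\times(0,1]$. So $\mathrm{res}_0$ is an isomorphism. Hence so are $\Phi_I$ and $\mathrm{res}_\sigma$. Writing $I'=I\setminus\{\sigma\}$, this means
\begin{equation}\label{vanish}
H^*_c(\cZ_{I'})=0 .
\end{equation}

\emph{Step 3: jets centered at the origin.} Let $\mathcal H_{\sigma'}=f_{\sigma'}^{-1}(0)\cap B$. The tube $T_{\sigma'}\cong T_0$ is contractible. It retracts onto arbitrarily thin tubes around $\mathcal H_{\sigma'}$, since zero is its only critical value. So $\mathcal H_{\sigma'}$ is acyclic, and proper base change gives $H_c^*(\mathcal H_{I'})=H_c^*(I')=0$. The boundaries and the origins form trivial families over $I'$. So the family obtained by removing them also has vanishing $H_c^*$.

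The open part $\{\gamma(0)\ne0\}$ of $\cZ_{I'}$ is a $\C^{nl}$--bundle over this last family. Let $\cZ'$ denote the closed part $\{\gamma(0)=0\}$. From (\ref{vanish}) we get $H_c^*(\cZ'_{I'})=0$.

Now let $\gamma$ be an $l$--jet whose $m$--jet is in $\cX_m(f_{\sigma'})$. There is a unique $\varphi=t+c_2t^2+\dots+c_{l-m+1}t^{l-m+1}$ with $\varphi^m=f_{\sigma'}(\gamma)$ modulo $t^{l+1}$. The map $\gamma\mapsto(\gamma\circ\varphi^{-1},\varphi)$ is an isomorphism
\[
\cX_m\times\C^{(n+1)(l-m)}\cong\cZ'\times\C^{l-m}
\]
over $S$. Therefore $H_c^*(\pi^{-1}(I'))=0$.

This says that the specialization map from the stalk of $R^k\pi_!\Z$ at $0$ to its stalk at $\sigma$ is an isomorphism for all $k$. The sheaf is constructible, so it is locally constant on a punctured disk around $0$. The image of the specialization map is invariant under the local monodromy. Hence the sheaf is constant on the whole disk.

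\emph{Step 4: Hodge structures.} We use two results of Saito \cite[Theorem 3.27 and Section 4]{Sa}. First, $R\pi_!\mathbb Q$ underlies a complex of mixed Hodge modules, compatibly with base change. Second, a mixed Hodge module on a smooth variety whose underlying perverse sheaf is a shifted local system is an admissible variation of mixed Hodge structure. We have shown that all $R^k\pi_!\mathbb Q$ are local systems. So up to a shift they are the perverse cohomology sheaves of $R\pi_!\mathbb Q$. They are therefore variations, with fibers $H_c^k(\cX_m(f_\sigma))$.
\end{proof}

\paragraph{Proof of part B of Theorem \ref{main}}
\begin{proof}
In the setting of part \textbf{A}, the roots of unity act on the variation by automorphisms. So the Hodge numbers of each eigenspace are locally constant on $S$.

Now take any $\mu$--constant family and fix $m$. Truncate $f_\sigma$ at a degree $d\ge\max(m,\mu+1)$. This does not change $\cX_m$, and by finite determinacy it does not change the Milnor number. We get a path in the set of polynomials of degree at most $d$ which vanish at the origin and have Milnor number $\mu$ there. This is a locally closed algebraic set. Two points in one of its connected components are joined by a chain of irreducible algebraic curves. Applying part \textbf{A} to their normalizations proves that the Hodge numbers are constant. The statements on zeta functions follow from the definition and (\ref{top}).
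\end{proof}

\paragraph{Proof of Corollary \ref{cor}}
\begin{proof}
1. The poles are constant by part \textbf{B}. The monodromy eigenvalues at the origin are constant by \cite{Va}, and at smooth points the only eigenvalue is $1$.

2. As in part \textbf{B} we may work over a smooth connected curve $S$. The multiplicity is the least $m$ with $\cX_m\ne\emptyset$, so it is constant. For this $m$, the locus $\cX_m(f_\sigma)$ is the product of an affine space with $\{f^{in}_\sigma=1\}$, where $f_\sigma^{in}$ is the initial form. The group $\Z/m$ acts freely, and the quotient is a vector bundle over the complement of the projectivized tangent cone in $\mathbb P^n$.

The spectral sequence with terms $H^a(\Z/m,R^b\pi_!\Z)$ shows that the compactly supported cohomology sheaves of these complements are locally constant on $S$. Hence so are the cohomology sheaves of the tangent cones. Since the latter family is proper, these sheaves form a sheaf of rings whose stalks are the cohomology rings of the fibers.

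3. Let the critical loci have dimension $d$, and let $\lambda^{(0)},\dots,\lambda^{(d)}$ be the L\^e numbers. Massey's uniform L\^e--Iomdine formulas \cite[Chapter 4]{Ma} state the following. For $0\ll j_0\ll\dots\ll j_{d-1}$ and all $\sigma$ near a given parameter, the germ $f_\sigma+\sum_{a<d}z_a^{j_a}$ has an isolated critical point, with Milnor number $\sum_k\lambda^{(k)}\prod_{a<k}(j_a-1)$. This is a $\mu$--constant family. If all $j_a>m$, it has the same $m$--th contact loci as $f_\sigma$. So each Hodge number is locally constant, and hence constant on the disk.
\end{proof}

\end{document}
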